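\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\A{{\mathscr A}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}
\def\interior{\operatorname{int}}
\def\Ham{\operatorname{Ham}}
\def\Gr{\operatorname{Gr}}
\def\ep{\varepsilon}
\def\lead{\rightsquigarrow}

\begin{document}
\pagestyle{plain}

\title{Minimal coverings of closed symplectic manifolds by Darboux balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected symplectic manifold of dimension $2n \ge 4$.
We show that $M$ is covered by $k$ Hamiltonian images of a connected open set,
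once their total volume exceeds that of $M$ and $k$ is at least an explicit
topological constant. This constant is $n+1$ when $M$ is simply connected.
From this we compute the least number of Darboux balls which cover $M$,
for all simply connected $M$ and for all $M$ of dimension four.
This answers a question of Rudyak and Schlenk in these cases.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n \ge 4$,
with volume form $\omega^n/n!$. Given an open set $O \subset M$, we ask how many
images of $O$ under Hamiltonian diffeomorphisms are needed to cover $M$.
Their total volume must exceed $\vol(M)$. If $\omega$ is exact on $O$, there must also
be at least $n+1$ of them, because $[\omega]^n \ne 0$.
We will see that, for connected $O$ and simply connected $M$, nothing else is required.

The following terminology takes the fundamental group into account.
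\begin{itemize}
\item An open set $U \subset M$ is \textit{$\pi_1$-trivial} if every loop in $U$ is contractible in $M$.
\item $d(M)$ is the least integer $d$ such that $M$ is a union of $d+1$ $\pi_1$-trivial open sets.
Up to normalization, this is the one-dimensional category of Fox \cite{Fox}.
\end{itemize}
One has $d(M)=0$ exactly when $M$ is simply connected.
If $\pi_1(M)$ is free then $d(M) \le 1$, as one sees by mapping $M$ to a graph.
The open stars of a barycentric subdivision, grouped by dimension, show that $d(M) \le 2n$ in all cases.

\begin{thm}\label{thm:main}
Let $O \subset M$ be a connected open set, and let $k$ be an integer with
\[
k \cdot \vol(O) > \vol(M), \qquad k \ge n+1+\lfloor d(M)/2 \rfloor .
\]
Then there are Hamiltonian diffeomorphisms $\psi_1,\ldots,\psi_k$ of $M$ such that
\[
M=\psi_1(O) \cup \cdots \cup \psi_k(O).
\]
\end{thm}

\subsection{Minimal atlases}
A \textit{Darboux ball} in $M$ is the image of a symplectic embedding of a standard open ball
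$\{ z \in \C^n \mid \pi|z|^2<a\}$. The Gromov width $\Gr(M,\omega)$ is the supremum of the
numbers $a$ which occur. Rudyak and Schlenk \cite{RS} studied the least number
$S_B(M,\omega)$ of Darboux balls which cover $M$. It is bounded below by the least number $B(M)$
of smoothly embedded open balls which cover $M$, and by
\[
\Gamma(M,\omega):= \biggl\lfloor \frac{n!\,\vol(M)}{\Gr(M,\omega)^n} \biggr\rfloor +1 .
\]
Put $\lambda(M,\omega):=\max\{B(M),\Gamma(M,\omega)\}$. The main theorem of \cite{RS} says that
\begin{equation}\label{eq:RS}
n+1 \le \lambda(M,\omega) \le S_B(M,\omega) \le \max\{\Gamma(M,\omega),\, 2n+1\}.
\end{equation}
In particular $S_B=\lambda$ when $\lambda \ge 2n+1$, and Rudyak and Schlenk ask whether
$S_B=\lambda$ always holds. Theorem \ref{thm:main} has the following consequence.

\begin{thm}\label{thm:atlas}
For every closed connected symplectic manifold of dimension $2n \ge 4$,
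\[
S_B(M,\omega) \le \max\bigl\{\Gamma(M,\omega),\ n+1+\lfloor d(M)/2 \rfloor\bigr\}.
\]
The equality $S_B(M,\omega)=\lambda(M,\omega)$ holds in each of the following cases.
\begin{enumerate}
\item $\pi_1(M)$ is trivial or free. In this case $S_B(M,\omega)=\max\{\Gamma(M,\omega),n+1\}$.
\item $d(M) \ge 2n-1$.
\item $\dim M=4$.
\end{enumerate}
\end{thm}

Here are some values which \eqref{eq:RS} does not determine.

\begin{cor}\label{cor:examples}
The product of two spheres of areas $a \ge b$ has $S_B=\lfloor 2a/b \rfloor+1$.
In particular, the product of two spheres of equal area is covered by three Darboux balls.
The Grassmannians of $2$-planes in $\C^4$ and $\C^5$ have $S_B=5$ and $S_B=7$, respectively.
\end{cor}

\begin{rem}\label{rem:open}
We do not answer the question of Rudyak and Schlenk when $n \ge 3$ and $2 \le d(M) \le 2n-2$.
In that range Theorem \ref{thm:atlas} gives $S_B-\lambda \le n/2$, whereas \eqref{eq:RS} gives
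$S_B - \lambda \le n$. We know of no earlier general improvement of \eqref{eq:RS}.
\end{rem}

\subsection{Inradius and sets of codimension two}
The number $2n+1$ in \eqref{eq:RS} comes from dimension theory. In \cite{RS} each ball swallows a
family of disjoint small cubes, and $2n+1$ such families are needed to cover $M$.
In other words, each ball lowers the dimension of the uncovered set by one.
We will lower it by two.

The idea comes from Irie's estimate \cite[Theorem 1.6]{Ir1}: the Floer-Hofer capacity of the disc
cotangent bundle $D^*V$ of a domain $V$ in Euclidean space is comparable to the inradius of $V$.
The estimate depends only on the distance to the complement of $V$, however thin that complement is.
So if we puncture a planar domain along a fine net, we remove from $D^*V$ only an arbitrarily thin
neighborhood of a set of codimension two, and yet the capacity becomes small.
The same mechanism appears for the displacement energy in \cite{Vit} and \cite{Ir2}.

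We do not use Irie's theorem itself, but a version of this mechanism in a flow box of a hypersurface.
We open the punctures of a plane into slits. On the slit plane there are functions of
small size with a prescribed derivative in one direction, and their Hamiltonian flows move the hypersurface
along itself in ways that no Hamiltonian flow could before the puncturing.
It follows that, once sets of codimension two are removed, a neighborhood of a polyhedron of positive
codimension can be pushed close to its $1$-skeleton. A graph is then easy to push into a ball.

\begin{rem}
Several other ingredients have earlier sources. Moving small cubes into a prescribed set goes back to
Katok \cite{Ka} and is the method of \cite{RS}. Lifting one sheet over another, as in Section 5.3,
is the basic step of symplectic folding \cite{LM}. Lemma \ref{lem:arc} is a form of the $h$-principle for
curves; compare \cite{BO}. That the removal of a thin set can destroy symplectic rigidity is the theme of
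\cite{Bi}, \cite{SSVZ}, \cite{HHO} and \cite{OS}, and squeezing of sets which are negligible in the middle
dimension is studied in \cite{GZ}. Our treatment of the fundamental group uses Ostrand's covering
trick \cite{Os}, and the term $\lfloor d(M)/2 \rfloor$ parallels Dranishnikov's bound \cite{Dr} for the
Lusternik-Schnirelmann category.
\end{rem}

\subsection{Organization of the paper}
Section 2 makes precise what it means to move a set after removing sets of codimension two,
and states the key result, Theorem \ref{thm:cell}.
Section 3 introduces the sets which will end up in the images of $O$, which we call cores.
There we show that a core can be enlarged in two ways:

\textbf{Step 1:} It can absorb a neighborhood of a polyhedron of positive codimension,
except for sets of codimension two (Proposition \ref{prop:thin}).

\textbf{Step 2:} It can absorb a compact set of small volume, except for a set of codimension one
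(Proposition \ref{prop:fat}).

Section 4 combines these steps to prove Theorem \ref{thm:main}.
Theorem \ref{thm:cell} is proved in Section 5, which depends only on Section 2.
Theorem \ref{thm:atlas} and Corollary \ref{cor:examples} are deduced in Section 6.

\section{Cuts}

\subsection{Conventions}
The Hamiltonian vector field of a function $G$ is defined by $\omega(X_G,\cdot\,)=-dG$.
For an open set $W \subset M$, we write $\Ham_c(W)$ for the group of time-one maps of
Hamiltonian isotopies with compact support in $W$. We fix a Riemannian metric on $M$ to measure distances.
A \textit{polyhedron} in $M$ is the image of a compact Euclidean polyhedron under a smooth embedding
of a neighborhood of it in some $\R^m$.

We will use the following standard fact. A smooth path of symplectic embeddings of a compact convex
body in $\R^{2n}$ into $M$ is induced by a Hamiltonian isotopy, whose support can be taken in any
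neighborhood of the set swept out by the path.

\subsection{Moving sets after cuts}
Fix an open set $W \subset M$.

\begin{defn}
A \textit{cut} is a triple $(u,C,V)$, where $u$ is a smooth map from an open subset of $M$ to $\R^2$,
$C$ is a compact subset of the domain of $u$, and $V \subset \R^2$ is open and nonempty.
For $v \in V$ we put $S_v:=C \cap u^{-1}(v)$.

For an open set $U \subset M$, we define families $\A_r(U)$ of compact subsets of $M$ by induction on $r$.
\begin{itemize}
\item $Y \in \A_0(U)$ if $\psi(Y) \subset U$ for some $\psi \in \Ham_c(W)$.
\item $Y \in \A_{r+1}(U)$ if there is a cut such that, for every $v \in V$,
every compact subset of $Y \setminus S_v$ belongs to $\A_r(U)$.
\end{itemize}
For compact sets $X,X' \subset M$, we write $X \lead X'$ if for every open set $U \supset X'$ there are
an integer $r$ and a compact neighborhood $N$ of $X$ with $N \in \A_r(U)$.
\end{defn}

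Two features of this definition matter later. The value $v$ is free to vary in an open set,
so it can be chosen generically. Also, $N$ is fixed before we decide how much of it is removed near $S_v$.

Each family $\A_r(U)$ is invariant under $\Ham_c(W)$ and closed under passing to compact subsets.

\begin{lem}\label{lem:formal}
The relation $\lead$ has the following properties.
\begin{enumerate}
\item If $\psi \in \Ham_c(W)$ and $\psi(X) \subset X'$, then $X \lead X'$.
\item If $X \lead X'$ and $X' \lead X''$, then $X \lead X''$.
\item If every neighborhood of $X'$ contains a compact set $X''$ with $X \lead X''$, then $X \lead X'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) and (3) follow directly from the definition. For (2), let $U \supset X''$ be open.
Choose a compact neighborhood $N' \in \A_{r'}(U)$ of $X'$, and then a compact neighborhood
$N \in \A_r(\interior N')$ of $X$. We have $\A_0(\interior N') \subset \A_{r'}(U)$, and by induction
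$\A_j(\interior N') \subset \A_{j+r'}(U)$ for all $j$. So $N \in \A_{r+r'}(U)$.
\end{proof}

The next result contains all the symplectic flexibility that is new in this paper.
Its proof occupies Section 5.

\begin{thm}\label{thm:cell}
Let $X \subset M$ be compact, and let $\sigma \subset X \cap W$ be relatively open in $X$.
Suppose that $\sigma$ is a submanifold of $M$ diffeomorphic to $\R^m$, where $2 \le m \le 2n-1$.
Then $X \lead X \setminus \sigma$.
\end{thm}

\section{Cores}

In this section $O \subset M$ is an open set diffeomorphic to a ball.
Let $\tilde M \to M$ be the universal covering, and fix a lift $\tilde O \subset \tilde M$ of $O$.
A \textit{section} is a continuous section of this covering. A section over a compact set
extends to a neighborhood of that set. When $M$ is simply connected, all statements about sections
and lifts can be ignored.

A Hamiltonian isotopy from the identity to $\psi$ lifts to an isotopy of $\tilde M$ from the identity
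to a map $\tilde\psi$. If the isotopy is supported in the domain of a section $s$, then
$\tilde\psi \circ s=s \circ \psi$.

\subsection{Handlebodies and cores}
A \textit{handlebody} is a compact submanifold $H \subset M$ of codimension zero which is built from
$0$-handles and $1$-handles. It may be disconnected or empty. It is a regular neighborhood of a graph,
and a graph has codimension at least three. Hence, if $\Omega$ is a connected open set containing $H$, then
\begin{equation}\label{eq:complement}
\text{$\Omega \setminus H$ is connected, and $\pi_1(\Omega \setminus H) \to \pi_1(\Omega)$ is an isomorphism.}
\end{equation}
This remains true if we add to $H$ finitely many embedded closed cubes, disjoint from $H$ and from each other.

\begin{defn}
Let $F \subset M$ be compact. A \textit{core for $F$} is a handlebody $H$, together with a section $s$
over a neighborhood of $H \cup F$, such that $\tilde\psi(s(H)) \subset \tilde O$ for some Hamiltonian isotopy.
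\end{defn}

We usually omit $s$ from the notation. When we enlarge a core, the section is allowed to change.
A core has volume less than $\vol(O)$, and it remains a core when a thin collar is added to it.
The notion of a core does not change if $(O,\tilde O)$ is replaced by $(\psi^{-1}(O),\tilde\psi^{-1}(\tilde O))$.
So when we work with a single core, we may assume that $s(H) \subset \tilde O$.

\begin{lem}\label{lem:arc}
Let $(H,s)$ be a core for $F$. Let $\gamma$ be either a point outside $H$, or an embedded arc which meets $H$
exactly at its endpoints, transversally to $\partial H$. Suppose that $\gamma$ lies in the domain of $s$.
Then the union of $H$ and a sufficiently thin handle along $\gamma$ is a core for $F$, with the same section.
\end{lem}
\begin{proof}
Assume that $s(H) \subset \tilde O$. It suffices to find a Hamiltonian isotopy, supported in $M \setminus H$,
whose lift takes $s(\gamma)$ into $\tilde O$. If $\gamma$ is a point, \eqref{eq:complement} gives a path in
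$M \setminus H$ whose lift runs from $s(\gamma)$ to $\tilde O$, and we move the point along it.

Let $\gamma$ be an arc. Remove short end segments, which lie in $O$. The remaining arc has a lift with both
ends in $\tilde O$, so it is homotopic in $M$, with fixed ends, to any path in $O \setminus H$ with the same ends.
By \eqref{eq:complement} such a path exists, and the homotopy can be taken in $M \setminus H$.
Since $\dim M \ge 4$, general position yields an isotopy $(\gamma_\tau)_{0 \le \tau \le 1}$ of embedded arcs
with $\gamma_0=\gamma$ and $\gamma_1 \subset O$, which is constant near the ends and
meets $H$ only at the endpoints.

Suppose first that the flux $\int \omega(\partial_\tau \gamma_\tau, \partial_t \gamma_\tau)\,dt$ vanishes
for every $\tau$. Then the covector field $-\omega(\partial_\tau\gamma_\tau,\cdot\,)$ along $\gamma_\tau$ is the
differential, along $\gamma_\tau$, of a function with compact support in $M \setminus H$.
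These functions can be chosen smoothly in $\tau$, and they generate the isotopy.

In general we correct the flux. Choose a point of an end segment which does not move, and a small Darboux
chart in $O \setminus H$ around it which the moving part never enters. We may assume that the arc is
$t \mapsto (t,0,\ldots,0)$ in this chart, and that the third and fourth coordinates are conjugate. Replace this piece by
\[
t \mapsto \bigl(t,\,0,\,a\,x(t),\,b\,z(t),\,0,\ldots,0\bigr), \qquad |a|,|b| \le 1,
\]
where $x$ and $z$ have compact support and are small in $C^0$. By letting them oscillate, we can make
$I:=\int x\,dz$ as large as we wish. The flux of a path $(a(\tau),b(\tau))$ is $\pm I \frac{d}{d\tau}(ab)$.
First raise $a$ from $0$ to $1$ with $b=0$. Then run $\gamma_\tau$, choosing $b(\tau)$ so that the total
flux vanishes at each time. The resulting Hamiltonian isotopy takes $\gamma$ into $O$ and fixes its endpoints,
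so its lift takes $s(\gamma)$ into $\tilde O$.
\end{proof}

\subsection{Absorbing polyhedra}

\begin{prop}\label{prop:thin}
Let $H$ be a core for $F$, let $X \subset F$ be a polyhedron of dimension at most $2n-1$, and let $\ep>0$.
Then one can choose open sets $W,U$, an integer $r$, and a compact neighborhood $N \in \A_r(U)$ of $X$
with the following property. Every $Y \in \A_0(U)$ lies in the interior of a core $H' \supset H$ for $F$
such that $\vol(H')<\vol(H)+\ep$.
\end{prop}
\begin{proof}
Let $W_0$ be the domain of the section $s$, and put $W:=W_0 \setminus H$.
Add a thin collar to $H$ to obtain a core $H^+ \subset W_0$.
Triangulate $X$ so finely that the union $X_0$ of the closed simplices which meet $H$ lies in $\interior H^+$.

Remove from $X$ the open simplices of dimension at least two which are not contained in $X_0$,
one at a time, in order of nonincreasing dimension. Each of them lies in $W$, and it is relatively open
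in what is left of $X$ when its turn comes. Theorem \ref{thm:cell} and Lemma \ref{lem:formal} give
\[
X \lead X_0 \cup X^{(1)},
\]
where $X^{(1)}$ is the $1$-skeleton.

By adjusting the collar, we may assume that $\partial H^+$ misses the vertices and is transverse to the edges.
Apply Lemma \ref{lem:arc} to the vertices outside $H^+$, then to the remaining pieces of edges, and
add another collar. We obtain a core $(H_1,s)$ with $H_1 \subset W_0$ and $\vol(H_1)<\vol(H)+\ep$, whose interior
$U$ contains $H^+ \cup X^{(1)}$. Since $U \supset X_0 \cup X^{(1)}$, some compact neighborhood $N$ of $X$
belongs to some $\A_r(U)$.

Let $Y \in \A_0(U)$, say $\psi(Y) \subset U$ with $\psi \in \Ham_c(W)$. Put $H':=\psi^{-1}(H_1)$.
This handlebody lies in $W_0$, contains $H$, and contains $Y$ in its interior.
It is a core because $\tilde\psi(s(H'))=s(H_1)$.
\end{proof}

\subsection{Absorbing cubes}
A \textit{Darboux cube of side $\Delta$} is the image of $[0,\Delta]^{2n}$ under a symplectic embedding of a
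neighborhood. Divide such a cube into $L^{2n}$ equal \textit{small cubes}.
An \textit{$L$-load} of the cube is a union of compact convex bodies, at most one in the interior of each small cube.

\begin{lem}\label{lem:transport}
Let $Q,Q'$ be disjoint Darboux cubes of the same side. Let $\gamma$ be an embedded arc from an interior point
of a facet of $Q$ to an interior point of a facet of $Q'$, which is a segment perpendicular to the facet near each end
and does not otherwise meet $Q \cup Q'$. Let $\Omega$ be an open set containing
$\interior Q \cup \gamma \cup \interior Q'$. If $L$ is large enough, every $L$-load of $Q$ is taken to an
$L$-load of $Q'$ by a Hamiltonian isotopy with compact support in $\Omega$.
\end{lem}
\begin{proof}
Choose a smooth family of Darboux charts $\chi_t$, $0 \le t \le 1$, from a fixed small ball into $\Omega$,
with $\chi_t(0)=\gamma(t)$. We require them to be translates of the coordinates of $Q$ for $t$ near $0$, and
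of the coordinates of $Q'$ for $t$ near $1$. This is possible because the linear symplectic group is connected.

Let $e \subset Q$ and $e' \subset Q'$ be small cubes containing $\gamma(0)$ and $\gamma(1)$.
The maps $\chi_t \circ \chi_0^{-1}$ carry $e$ along $\gamma$. If we insert a translation of size $O(1/L)$
halfway, then $e$ arrives exactly at $e'$. For large $L$, the moving cube leaves $Q$ perpendicularly to the facet,
stays away from $Q \cup Q'$, and enters $Q'$ perpendicularly. So a convex body in $\interior e$ can be moved into
$\interior e'$, if the latter is empty, without disturbing the interiors of the other small cubes.

Inside $Q$ or $Q'$, a body can be translated into an empty small cube which shares a facet with its own.
Now repeat the following. Take an occupied small cube of $Q$ which is nearest to $e$ in the adjacency graph,
and slide its body to $e$ along a shortest path. Carry it to $e'$. Then slide it along a shortest path to an empty
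small cube of $Q'$ which is farthest from $e'$. None of these paths is blocked.
\end{proof}

Given a Darboux chart with coordinates $x_1,\ldots,x_{2n}$ and $\delta>0$, let $P_\delta$ be the set of points
of the chart where some $x_j$ belongs to $\delta\Z$.

\begin{prop}\label{prop:fat}
Let $H$ be a core for $F$, let $K$ be a compact subset of a Darboux chart, and let $\ep>0$. Suppose that
\[
\vol(H)+3\vol(K)<\vol(O).
\]
Then there are arbitrarily small rational numbers $\delta>0$ with the following property.
Every compact set $Y \subset K \setminus P_\delta$ lies in the interior of a core $H' \supset H$ for $F$
such that $\vol(H')<\vol(H)+\vol(K)+\ep$.
\end{prop}
\begin{proof}
Add three successive thin collars to $H$, obtaining cores $H_0 \subset H_1 \subset H_2$ with the section $s$.
We may assume that $s(H_2) \subset \tilde O$. Choose the collars, and a compact neighborhood $K^+$ of $K$ in the chart, so that
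\[
\vol(H_2)+3\vol(K^+)<\vol(O), \qquad \vol(H_2)+\vol(K^+)<\vol(H)+\vol(K)+\ep.
\]
For a rational $\Delta>0$, call the closed cubes of the grid $P_\Delta$ which meet $K$ \textit{tiles}, and let $m$ be
their number. If $\Delta$ is small, the following hold.
\begin{itemize}
\item The tiles lie in $K^+$. Every tile which meets $H_2 \cup F$ lies in the domain of $s$.
\item No tile meets both $H$ and $M \setminus H_0$, both $H_0$ and $M \setminus H_1$, or both $H_1$ and $M \setminus H_2$.
\item $O \setminus (H_2 \cup K^+)$ contains $2m$ disjoint Darboux cubes $T_1,T_1',\ldots,T_m,T_m'$ of side $\Delta$.
\end{itemize}
The last claim holds because $m\Delta^{2n} \le \vol(K^+)$, while that open set has volume greater than $2\vol(K^+)$.
For each tile $Q$ choose a section $s_Q$ over $Q$, equal to $s$ if $Q$ meets $H_2 \cup F$.
Let $\Omega$ be the complement in $M$ of $H_2$ and all the $T_j,T_j'$. By \eqref{eq:complement} it is connected, and
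$\pi_1(\Omega)=\pi_1(M)$.

\textit{Choice of routes.} We select tiles $Q_1,Q_2,\ldots$ one after another. Suppose that $Q_1,\ldots,Q_{j-1}$ have been
selected, and that some remaining tile is not contained in $H_2$. Follow a generic arc in $\Omega$ from a facet of $T_j$
to the interior of that tile, and stop when it first meets a remaining tile. Call this tile $Q_j$.
It is not contained in $H_2$, so it is disjoint from $H_1$.
Let $\Omega_j$ be the union of $\interior Q_j$, $\interior T_j$ and a thin tube around the arc. It is simply connected,
and it misses $H_1$, the interiors of the other remaining tiles, and the cubes $T_i$ $(i \ne j)$ and $T_i'$.
When the selection stops, all remaining tiles lie in $H_2$.

The lift $s_{Q_j}$ determines a lift of $\Omega_j$, and hence a lift $\tilde T_j$ of $T_j$.
Choose an arc in $\Omega$ from $T_j$ to $T_j'$ whose lift starting on $\tilde T_j$ ends in $\tilde O$.
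Let $\Omega_j'$ be the union of $\interior T_j$, $\interior T_j'$ and a thin tube around this arc.
We arrange all arcs to be as in Lemma \ref{lem:transport}. Take $L$ large enough for all of them, and put $\delta:=\Delta/L$.

\textit{Transport.} Given $Y$, choose a smooth convex body in the interior of each small cube of each tile,
so that the union $E$ of these bodies contains $Y$ in its interior. The bodies are pairwise disjoint.
Hence $s$ and the $s_Q$ define a section $s'$ over $H_2 \cup F \cup E$.
Move the load of $Q_j$ to $T_j$ within $\Omega_j$, for $j=1,2,\ldots$ in this order.
Then move the load of each $T_j$ to $T_j'$ within $\Omega_j'$.
This fixes $H_1$ and the loads of the remaining tiles. So the lifted isotopy takes $s'(H_1 \cup E)$ into $\tilde O$.

\textit{The new core.} There is a diffeomorphism $\Theta$, supported in the interiors of the small cubes,
which shrinks each body of $E$ to a ball disjoint from $\partial H_0$. Put $H':=\Theta^{-1}(H_0) \cup E$.
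Each body lies either inside or outside $\Theta^{-1}(H_0)$, so $H'$ is a handlebody.
Since $\Theta$ preserves each tile, $H \subset \Theta^{-1}(H_0) \subset H_1$.
Therefore $(H',s')$ is a core with the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We build $k$ cores whose union is $M$. Section 4.1 distributes the work among them,
Section 4.2 shows how to cover sets of positive codimension, and Section 4.3 completes the proof.
We write $d:=d(M)$. The hypothesis on $k$ gives
\begin{equation}\label{eq:count}
2k-d \ge 2n+1 .
\end{equation}
Since $d \le 2n$, it also gives $k \ge d+1$.

\subsection{Setup}
A connected manifold of finite volume contains an embedded closed ball of almost full volume:
join many disjoint small balls by thin tubes. So we may assume that $O$ is diffeomorphic to a ball.
Choose $\mu>0$ with
\begin{equation}\label{eq:mu}
\vol(M)/k+6\mu<\vol(O).
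\end{equation}

\begin{lem}\label{lem:cover}
There are $\pi_1$-trivial open sets $U_1,\ldots,U_k$ such that every point of $M$ lies in at least $k-d$ of them,
and $U_1 \cap U_2$ contains a compact set whose complement has volume less than $\mu$.
\end{lem}
\begin{proof}
The first property is obtained by Ostrand's argument. Suppose that $U_1,\ldots,U_l$ cover every point at least
$l-d$ times; such sets exist for $l=d+1$. For each $I \subset \{1,\ldots,l\}$ with $|I|=l-d$, consider the set
$M \setminus \bigcup_{i \notin I}U_i$. These sets are compact and pairwise disjoint, each lies in some $U_i$,
and their union is the set of points covered exactly $l-d$ times. Let $U_{l+1}$ be a union of disjoint open
neighborhoods of them, each contained in some $U_i$. It is $\pi_1$-trivial, and now every point is covered at
least $l+1-d$ times. Continue until $l=k$.

Two of the sets intersect. Otherwise one of them would equal $M$, so $d=0$ and every point would be covered $k$ times.
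After renumbering, $U_1 \cap U_2$ contains a closed ball. Apply to the whole cover a diffeomorphism of $M$
which takes this ball to a ball of almost full volume.
\end{proof}

Triangulate $M$, and let $K_1,\ldots,K_q$ be the closed simplices of dimension $2n$.
Put $A_j:=\{ i \mid K_j \subset U_i\}$. If the triangulation is fine enough, then each $K_j$ lies in a Darboux chart,
$\vol(K_j)<\mu$, $|A_j| \ge k-d$, and the simplices with $|A_j|=1$ have total volume less than $\mu$.
We can therefore choose indices $c_j \in \{1,\ldots,k\}$ and $p_j \in A_j \setminus \{c_j\}$ such that
\begin{equation}\label{eq:balance}
\sum_{j \,:\, c_j=i} \vol(K_j)<\vol(M)/k+2\mu \qquad (1 \le i \le k).
\end{equation}
Indeed, the choice of $c_j$ is free when $|A_j| \ge 2$, and we assign these simplices one by one
to an index which has so far received the least volume.

Choose compact sets $F_i \subset U_i$ such that $K_j \subset \interior F_i$ whenever $i \in A_j$.
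From now on $H_i$ denotes a core for $F_i$. We start with $H_i=\emptyset$, which is a core because
there is a section over $U_i$, and we enlarge the $H_i$ finitely many times.

\subsection{Covering submanifolds}

\begin{lem}\label{lem:sub}
Let $A,A' \subset \{1,\ldots,k\}$ be disjoint, and suppose that
\[
0 \le m \le 2n-1, \qquad m<2|A|+|A'|.
\]
Let $Z$ be a compact subset of an $m$-dimensional submanifold $\Sigma \subset M$, with $Z \subset \interior F_i$ for
all $i \in A$. For any $\ep>0$, one can enlarge the cores $H_i$, $i \in A \cup A'$, increasing the volume of each
by less than $\ep$, so that their interiors cover $Z$.
\end{lem}
\begin{proof}
We use induction on $|A|+|A'|$, with the convention that a manifold of negative dimension is empty.
If $|A|+|A'|=0$ there is nothing to prove. Cover $Z$ by finitely many smooth closed $m$-simplices in $\Sigma$,
each contained in a Darboux chart and in $\interior F_i$ for all $i \in A$. They can be treated one after another,
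so we may assume that $Z$ is such a simplex. The number of enlargements in each step below is known before
they are made, so we can keep their total volume below $\ep$.

Suppose that $A'$ contains an index $c$. By Sard's theorem, after translating the coordinates, all hyperplanes
$\{x_j=a\}$ with $a \in \Q$ are transverse to $\Sigma$. Apply Proposition \ref{prop:fat} to $H_c$ and $K=Z$,
which has volume zero. The set $Z \cap P_\delta$ is a finite union of compact subsets of submanifolds of dimension $m-1$.
By induction it can be covered by the interiors of the cores with indices in $A \cup A' \setminus \{c\}$.
This does not change $H_c$. The uncovered part of $Z$ is a compact subset of $Z \setminus P_\delta$,
and $H_c$ absorbs it.

Suppose now that $A'=\emptyset$, and take $p \in A$. Apply Proposition \ref{prop:thin} to $H_p$ and $X=Z$.
Then $Y_0:=Z$ belongs to $\A_r(U)$. Suppose that $j<r$, that $Y_j \subset Z$ belongs to $\A_{r-j}(U)$, and that
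$Z \setminus Y_j$ is already covered. Let $(u,C,V)$ be a cut for $Y_j$ as in the definition, and choose a regular value
$v \in V$ of $u|_\Sigma$. Then $Z \cap S_v$ is a compact subset of a submanifold of dimension $m-2$.
By induction we cover it using the indices in $A \setminus \{p\}$. The set
\[
Y_{j+1}:=Y_j \setminus \bigcup_{i \in A \setminus \{p\}} \interior H_i
\]
is a compact subset of $Y_j \setminus S_v$, so it belongs to $\A_{r-j-1}(U)$.
After $r$ steps we reach $Y_r \in \A_0(U)$. The core $H_p$ has not changed, so it can absorb $Y_r$.
\end{proof}

\subsection{Covering simplices}

\begin{lem}\label{lem:simplex}
Suppose that $\vol(H_{c_j})+3\vol(K_j)<\vol(O)$, and let $\ep>0$.
One can enlarge the cores so that they cover $K_j$, increasing the volume of $H_{c_j}$ by less than
$\vol(K_j)+\ep$ and that of every other core by less than $\ep$.
\end{lem}
\begin{proof}
We drop the subscript from $K_j,A_j,c_j,p_j$, and let $A'$ be the complement of $A$ in $\{1,\ldots,k\}$.
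Apply Proposition \ref{prop:fat} to $H_c$ and $K$. Let $X$ be the union of the boundaries of the cubes of the
grid $P_\delta$ which meet $K$. This is a polyhedron of dimension $2n-1$ containing $K \cap P_\delta$,
and $X \subset F_p$ if $\delta$ is small. Proposition \ref{prop:thin}, applied to $H_p$ and $X$, gives a
compact neighborhood $N \in \A_r(U)$ of $X$.

Since $K \setminus \interior N$ is a compact subset of $K \setminus P_\delta$, the core $H_c$ absorbs it.
As $c \ne p$, this does not change $H_p$. It remains to cover $Y_0:=K \cap N \in \A_r(U)$.

We proceed in $r$ steps, as at the end of the proof of Lemma \ref{lem:sub}. At each step we choose a regular value
$v \in V$ of the map $u$ of the cut. Then $K \cap S_v$ is a compact subset of a submanifold of dimension $2n-2$.
By \eqref{eq:count},
\[
2|A \setminus \{p\}|+|A'| = k+|A|-2 \ge 2k-d-2 > 2n-2 .
\]
So Lemma \ref{lem:sub} covers $K \cap S_v$ by the interiors of the cores other than $H_p$, and we pass to the
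part which is still uncovered. After $r$ steps this part belongs to $\A_0(U)$, and $H_p$ absorbs it.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Apply Lemma \ref{lem:simplex} to $K_1,\ldots,K_q$ in turn, with $\ep=\mu/q$.
By \eqref{eq:balance}, every core has volume less than $\vol(M)/k+3\mu$ at all times.
Together with \eqref{eq:mu} and $\vol(K_j)<\mu$, this verifies the hypothesis of the lemma at each step.
In the end $M=H_1 \cup \cdots \cup H_k$, and each $H_i$ lies in a Hamiltonian image of $O$.
\end{proof}

\section{Removing cells}

In this section we prove Theorem \ref{thm:cell}. The only cut that we construct is in Lemma \ref{lem:slit}.
Everything else follows from that lemma by composing and taking limits.

A \textit{flow box} is a relatively compact open subset $R=J \times (-h_0,h_0) \times D$ of $W$, in Darboux coordinates
$(t,h,y)$ with $\omega=dh \wedge dt+\omega_0$. Here $J$ is an open interval, and $D$ is an open ball around the origin
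in $(\R^{2n-2},\omega_0)$. In these coordinates a Hamiltonian $G$ gives $\dot t=\partial_h G$ and $\dot h=-\partial_t G$.
Every point of a hypersurface in $W$ lies in a flow box in which the hypersurface is $\{h=0\}$.

\subsection{Opening punctures into slits}
Fix a flow box $R$ and the following data.
\begin{itemize}
\item A function $f \in C_c^\infty(D)$ with $f \ge 0$. Its Hamiltonian flow on $D$ is denoted by $\varphi_f^s$.
\item Numbers $0<l_1<\cdots<l_m<\max f$.
\item Open intervals $J_1,\ldots,J_m$ with closures in $J$, and functions $\beta \in C_c^\infty(J)$, $\beta_i \in C_c^\infty(J_i)$.
\end{itemize}
On $J \times [0,\max f]$ define
\[
G(t,l):=\beta(t)\,l-\sum_{l_i<l}\beta_i(t).
\]
This function jumps across the slits $\supp\beta_i \times \{l_i\}$, and $\partial_l G=\beta$ away from them.
Assume that $\sup|\partial_t G|<h_0$, and put
\[
\Phi(t,0,y):=\bigl(t,\ -\partial_t G(t,f(y)),\ \varphi_f^{\beta(t)}(y)\bigr).
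\]
When $f(y)=l_i$ we let $\Phi$ take two values, given by the two one-sided limits of $\partial_t G$.
Outside $R$ we let $\Phi$ be the identity.

For a compact set $X$ with $X \cap R \subset \{h=0\}$, let $X^+$ be the union of $X$ and all segments
$\bar J_i \times \{0\} \times \{y\}$, $y \in \supp f$, which meet $X$. The sets $X^+$ and $\Phi(X^+)$ are compact.

\begin{lem}\label{lem:slit}
$X \lead \Phi(X^+)$.
\end{lem}
\begin{proof}
Choose $h_1$ with $\sup|\partial_tG|<h_1<h_0$, and $\chi \in C_c^\infty(-h_0,h_0)$ equal to $1$ on $[-h_1,h_1]$.
Let $J_* \subset J$ be a compact interval whose interior contains $\supp \beta$ and all $\bar J_i$.
All Hamiltonians below are supported in the compact set $R_*:=J_* \times \supp\chi \times \supp f$.

Choose $a_i \in J_i$ and $\rho>0$ so that $[a_i-\rho,a_i+\rho] \subset J_i$, and so that the intervals
$(l_i-3\rho,l_i+3\rho)$ are disjoint and consist of positive numbers.
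Let $\zeta_i:\R \to [0,1]$ be smooth, supported in the $i$-th of these intervals, and equal to $1$ on $[l_i-2\rho,l_i+2\rho]$.

For small $\tau \in (0,\rho/2)$ we define a cut by
\begin{gather*}
u:=(t-a_i,\ f(y)-l_i) \quad \text{on } R \cap \{|f(y)-l_i|<2\rho\}, \qquad V:=(-\tau,\tau)^2,\\
C:=\bigcup_i \{|t-a_i| \le \rho,\ |h| \le h_1,\ |f(y)-l_i| \le \rho\}.
\end{gather*}
Let $N$ be a compact neighborhood of $X$, within distance $\tau$ of $X$, such that $N \cap R_* \subset \{|h| \le \tau\}$.
Given an open set $U \supset \Phi(X^+)$, we show that $N \in \A_1(U)$ if $\tau$ is small.

Let $v=(a,b) \in V$, and let $Y \subset N \setminus S_v$ be compact. There is $\eta \in (0,\rho/2)$ such that,
for each $i$, no point of $Y \cap R_*$ satisfies both
\[
|t-a_i-a| \le \eta \quad \text{and} \quad |f(y)-l_i-b| \le \eta .
\]
We have no control over $\eta$, so all estimates must be independent of it.

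\textit{First isotopy.} Choose diffeomorphisms $\theta_i$ of $J$, with compact support in $J_i$, such that
\[
\theta_i\bigl([a_i+a-\eta,\,a_i+a+\eta]\bigr) \supset \supp\beta_i, \qquad \theta_i' \ge \kappa .
\]
The constant $\kappa \in (0,1]$ can be taken independent of $\tau$, $v$ and $\eta$, because the short interval is stretched
and its complement in $J_i$ is compressed by a bounded factor. For $0 \le s \le 1$ put
\[
\theta^s(t,l):=t+s\sum_i \zeta_i(l)\bigl(\theta_i(t)-t\bigr).
\]
Then $\partial_t\theta^s \ge \kappa$, and $|\partial_l\theta^s|$ is bounded independently of $\tau$, $v$ and $\eta$.
Define $\xi_s$ by $\xi_s(\theta^s(t,l),l)=\partial_s\theta^s(t,l)$, and consider the Hamiltonian
$\chi(h)\,h\,\xi_s(t,f(y))$. Its flow preserves $f(y)$. Differentiating the definition of $\xi_s$ gives
\[
\partial_s(\partial_t\theta^s)=(\partial_t\xi_s)\,\partial_t\theta^s, \qquad
\partial_s\Bigl(\frac{\partial_l\theta^s}{\partial_t\theta^s}\Bigr)=\frac{\partial_l\xi_s}{\partial_t\theta^s}.
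\]
Hence, if $\tau/\kappa<h_1$, the flow on $\{|h| \le \tau\}$ is
\begin{equation}\label{eq:open}
(t,h,y) \mapsto \Bigl(\theta^s,\ \frac{h}{\partial_t\theta^s},\ \varphi_f^{\,h\,\partial_l\theta^s/\partial_t\theta^s}(y)\Bigr),
\end{equation}
where $\theta^s$ and its derivatives are evaluated at $(t,f(y))$.
Let $Y'$ be the image of $Y$ at time one. On $Y \cap R_*$, the coordinates $h$ and $y$ change by $O(\tau)$,
and $t$ is either fixed or moves within one of the $J_i$. Moreover, for each $i$, no point of $Y' \cap R_*$ satisfies both
\begin{equation}\label{eq:gap}
t \in \supp\beta_i \quad \text{and} \quad |f(y)-l_i-b| \le \eta .
\end{equation}

\textit{Second isotopy.} Let $w_i(l)$ be a smooth function equal to $0$ for $l \le l_i+b-\eta$ and to $1$ for $l \ge l_i+b+\eta$.
Consider the Hamiltonian
\[
\chi(h)\Bigl(\beta(t)f(y)-\sum_i \beta_i(t)\,w_i(f(y))\Bigr).
\]
Where $|h|<h_1$, its flow preserves $t$ and $f(y)$. Since $Y' \cap R_*$ avoids the regions \eqref{eq:gap},
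the time-one map on this set is
\begin{equation}\label{eq:flow}
(t,h,y) \mapsto \Bigl(t,\ h-\beta'(t)f(y)+\sum_{l_i+b<f(y)}\beta_i'(t),\ \varphi_f^{\beta(t)}(y)\Bigr).
\end{equation}
Indeed, along these trajectories $|h| \le \sup|\partial_tG|+O(\tau)$, which is less than $h_1$ for small $\tau$.

It remains to see that the final image of $Y$ lies in $U$ when $\tau$ is small, for all choices of $v$ and $Y$.
Take a sequence $\tau \to 0$ and, for each term, any such choices and a point of $Y$. Pass to subsequences as needed.
If the points lie outside $R_*$, they are not moved, and they converge to a point of $X$ fixed by $\Phi$.
Otherwise they converge to a point $(t,0,y) \in X$. By \eqref{eq:open} their first images converge to a point
$(t',0,y) \in X^+$. By \eqref{eq:flow} their final images converge to one of the values of $\Phi(t',0,y)$.
In both cases the final images eventually lie in $U$.
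\end{proof}

\subsection{Isotopies of a hypersurface}
Let $W_0 \subset W$ be open, and let $\Sigma$ be a hypersurface which is closed in $W_0$.
We extend compactly supported diffeomorphisms of $\Sigma$ by the identity to homeomorphisms of the compact set
$\hat\Sigma:=\Sigma \cup (M \setminus W_0)$.

\begin{prop}\label{prop:diff}
Let $\phi$ be the end of a compactly supported smooth isotopy of $\Sigma$ which starts at the identity.
Then $X \lead \phi(X)$ for every compact set $X \subset \hat\Sigma$.
\end{prop}
\begin{proof}
Call a compactly supported diffeomorphism of $\Sigma$ \textit{good} if it satisfies the conclusion.
By Lemma \ref{lem:formal}, good diffeomorphisms are closed under composition and uniform limits.
Let $\mathfrak g$ be the set of compactly supported vector fields on $\Sigma$ whose flow is good at all real times.
The flow of a sum or a Lie bracket of two vector fields is a uniform limit of compositions of their flows.
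So $\mathfrak g$ is a Lie algebra. Since $\phi$ is a uniform limit of compositions of autonomous flows,
it suffices to show that $\mathfrak g$ contains every compactly supported vector field.
By a partition of unity, we may work in a flow box $R \subset W_0$ with $\Sigma \cap R=\{h=0\}$.

(a) \textit{For $g \in C_c^\infty(J \times D)$, we have $g\,\partial_t \in \mathfrak g$.}
Indeed, this is the restriction to $\Sigma$ of the Hamiltonian vector field of $\chi(h)\,h\,g(t,y)$,
where $\chi$ is a cut-off function equal to $1$ near $0$.

(b) \textit{For $\beta \in C_c^\infty(J)$ and $0 \le f \in C_c^\infty(D)$, we have $\beta X_f \in \mathfrak g$.}
As $\beta$ is arbitrary, it suffices to treat the time-one map $\phi(t,y)=(t,\varphi_f^{\beta(t)}(y))$.
Given $\ep>0$, choose a partition of unity $\chi_1,\ldots,\chi_\nu$ on $\supp\beta$, subordinate to intervals
$I_1,\ldots,I_\nu$ of length less than $\ep$ with closures in $J$. Extend the indices periodically modulo $\nu$.
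For $\delta>0$, and for all $i \ge 1$ with $i\delta<\max f$, put
\[
l_i:=i\delta, \qquad J_i:=I_i, \qquad \beta_i:=\nu\delta\,\chi_i\,\beta .
\]
The corresponding punctures form a fine net in the $(t,l)$-plane.
Any $\nu$ consecutive functions $\beta_i$ add up to $\nu\delta\beta$. Hence $G$ and $\partial_tG$ are $O(\delta)$
for fixed $\ep$, although $\partial_lG=\beta$. For small $\delta$, Lemma \ref{lem:slit} gives $X \lead \Phi(X^+)$, and
$\Phi(X^+)$ is within distance $O(\delta)$ of $\phi(X^+)$. Every point of $X^+$ is obtained from a point of $X$ by
changing $t$ by at most $\ep$. Taking first $\ep$ and then $\delta$ small, we can make $\Phi(X^+)$ lie in any given
neighborhood of $\phi(X)$. So $X \lead \phi(X)$ by Lemma \ref{lem:formal} (3).

(c) We have
\[
[\,g\,\partial_t,\ \beta X_f\,]=g\beta' X_f-\beta\,(X_f g)\,\partial_t .
\]
By (a) and (b), $g\beta'X_f \in \mathfrak g$. Given $g$, choose $\beta$ and $f$ so that, on $\supp g$, we have
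$\beta'=1$ and $X_f$ is a prescribed coordinate vector field $\partial_{y_j}$. Then $g\,\partial_{y_j} \in \mathfrak g$.
Together with (a), this gives all vector fields with compact support in $\Sigma \cap R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cell}}
Choose a tubular neighborhood $W_0 \cong \R^m \times \R^{2n-m}$ of $\sigma$ in $W$ such that
$X \cap W_0=\sigma=\R^m \times \{0\}$. Then $\sigma$ lies in the hypersurface $\Sigma:=\R^m \times \R^{2n-m-1}$.
We first make a hole in $\sigma$, and then enlarge it.

\textit{Making a hole.} We claim that $X \lead X_1$ for some compact $X_1 \subset X$ which misses a point of $\sigma$.
By Proposition \ref{prop:diff}, this claim is unaffected if we apply a compactly supported isotopy of $\Sigma$ to $X$ and $\sigma$.
We may therefore straighten $\sigma$ near a point, and assume that there is a flow box $R \subset W_0$ with
\[
\Sigma \cap R=\{h=0\}, \qquad X \cap R=J \times \{0\} \times E .
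\]
Here $E$ is the intersection of $D$ with a linear subspace of dimension $m-1 \ge 1$.

Choose $0 \le f \in C_c^\infty(D)$ with $f(0)=2$, and put $E_+:=E \cap \{f \ge 1\}$, $E_-:=E \cap \{f \le 1\}$.
Choose $\alpha \in C_c^\infty(J)$ with $\alpha'=1$ on an open interval $J'$.
For small $\ep>0$, apply Lemma \ref{lem:slit} with $\beta=0$, the single level $l_1=1$, and $\beta_1=\ep\alpha$.
Since $X^+=X$, we get $X \lead X_\ep$, where
\[
X_\ep:=(X \setminus R) \cup (J \times \{0\} \times E_-) \cup \{(t,\ep\alpha'(t),y) \mid t \in J,\ y \in E_+\}.
\]
In the open set $J' \times (\ep/2,2\ep) \times D$, the set $X_\ep$ equals $J' \times \{\ep\} \times E_+$.
So Proposition \ref{prop:diff} applies to $X_\ep$ and the hypersurface $J' \times \{\ep\} \times D$.

Fix $t_0 \in J'$. The manifold $J' \times E$ is connected, and $E_+ \ne E$. Hence there is a compactly supported
isotopy of $J' \times D$ which preserves $J' \times E$, and whose end $\phi$ satisfies $(t_0,0) \notin \phi(J' \times E_+)$.
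Apply this isotopy at height $h=\ep$, and let $\ep \to 0$. By Lemma \ref{lem:formal} we obtain $X \lead X_1$, where
\[
X_1:=(X \setminus R) \cup (J \times \{0\} \times E_-) \cup \{(t,0,y) \mid (t,y) \in \phi(J \times E_+)\}.
\]
This is a compact subset of $X$. It misses $(t_0,0,0)$, because $0 \notin E_-$. The claim follows.

\textit{Enlarging the hole.} The set $X_1$ misses an open ball in $\sigma \cong \R^m$.
Let $U$ be an open neighborhood of $X \setminus \sigma$. Then $X \setminus U$ is a compact subset of $\sigma$.
Some compactly supported isotopy of $\sigma$ expands the ball until it contains $X \setminus U$.
Extend it to a compactly supported isotopy of $\Sigma$, with end $\phi$. Then $\phi(X_1) \subset U$, and
$X \lead X_1 \lead \phi(X_1)$ by Proposition \ref{prop:diff}. Lemma \ref{lem:formal} (3) gives
$X \lead X \setminus \sigma$. \qed

\section{Darboux balls}

It remains to prove the results of Section 1.2. For dimension four we need the following theorem.

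\begin{thm}[Dranishnikov, Katz and Rudyak \cite{DKR}]\label{thm:DKR}
Suppose that a closed connected manifold of dimension at least three is covered by three open sets,
each of which is contractible in the manifold. Then its fundamental group is free.
\end{thm}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:atlas}}]
Put $d:=d(M)$, $k_0:=n+1+\lfloor d/2 \rfloor$ and $k:=\max\{\Gamma(M,\omega),k_0\}$.
By the definition of $\Gamma$, we have $k \cdot \Gr(M,\omega)^n/n!>\vol(M)$.
So there is a Darboux ball $O$ with $k \cdot \vol(O)>\vol(M)$, and Theorem \ref{thm:main} gives $S_B(M,\omega) \le k$.

Since $S_B \ge \lambda$, equality holds whenever $B(M) \ge k_0$.
Now $[\omega]^n \ne 0$, and a ball is $\pi_1$-trivial. Hence
\begin{equation}\label{eq:lower}
B(M) \ge \max\{n+1,\ d+1\}.
\end{equation}
If $\pi_1(M)$ is free, then $d \le 1$ and $k_0=n+1$. This proves (1).
If $d$ equals $2n-1$ or $2n$, then $k_0=d+1$. This proves (2).
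In dimension four the only remaining case is $d=2$. There $k_0=4$, and $\pi_1(M)$ is not free,
so $B(M) \ge 4$ by Theorem \ref{thm:DKR}. This proves (3).
\end{proof}

In general, \eqref{eq:lower} gives
$S_B-\lambda \le \min\{\lfloor d/2 \rfloor,\ n-\lceil d/2 \rceil\} \le n/2$, as stated in Remark \ref{rem:open}.

\begin{proof}[\textbf{Proof of Corollary \ref{cor:examples}}]
All these manifolds are simply connected, so $S_B=\max\{\Gamma,n+1\}$.
The product of spheres of areas $a \ge b$ has volume $ab$, and Gromov width $b$ by the nonsqueezing theorem \cite{Gr}.
Hence $\Gamma=\lfloor 2a/b \rfloor+1 \ge 3$.

Normalize the symplectic form of a complex Grassmannian so that lines have area one.
Its Gromov width is then one \cite{KT}, \cite{Lu}, and $n!\,\vol(M)$ is the degree of the Pl\"ucker embedding.
For $2$-planes in $\C^4$ we have $n=4$ and the degree is $2$, so $S_B=\max\{3,5\}=5$.
For $2$-planes in $\C^5$ we have $n=6$ and the degree is $5$, so $S_B=\max\{6,7\}=7$.
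\end{proof}

\end{document}
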